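# Euler flows with prescribed multifractal scaling and Kolmogorov's 4/5 law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Robert and Vargas asked for a stationary, homogeneous, isotropic, incompressible random velocity field that solves the equations of motion, obeys the 4/5 law with positive dissipation, and is intermittent. We construct such fields as continuous weak solutions of the three-dimensional Euler equations with a smooth steady force, with scaling exponents understood in the logarithmic sense. The exponents can be prescribed: every concave $\zeta\ge0$ with $\zeta(q)\le q$ and $\zeta(3)\le1$ occurs. For $q\ge1$ these conditions are also necessary, so we determine all possible exponents of bounded Euler flows with nonzero mean dissipation. We also obtain a continuous, non-conservative solution of the unforced equations that lies in $L^q_tC^\beta_x$ for all $q\ge1$ and $\beta<1/q$.

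## 1. Introduction

Robert and Vargas [1] built multifractal random fields with skewed increments. Their fields with positive dissipation are not incompressible, and they left the incompressible case open. In Section 4 of [1] they also formulated the full problem, in which the field must in addition be a stationary solution of the Euler or Navier–Stokes equations. We treat this problem for the Euler equations
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=f,\qquad \operatorname{div}u=0 \tag{1}$$
on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$.

A *force* will be a nonzero, time-independent, divergence-free trigonometric polynomial of mean zero, such as $\sin(x_2)e_1$. Tori and spheres carry their normalized measures. Put
$$S_q(r,t)=\int_{\mathbb T^3}\!\int_{\mathbb S^2}\big|(u(x+re,t)-u(x,t))\cdot e\big|^q\,de\,dx .$$
Let $S_\parallel(r,t)$ be the same integral with $q=3$ and no absolute value. We write $S_q(r)$, $S_\parallel(r)$ and $\mathcal D$ for the long-time averages $\lim_{T\to\infty}\frac1T\int_0^T dt$ of $S_q(r,t)$, $S_\parallel(r,t)$ and $\int f\cdot u\,dx$. For a bounded solution, the mean injected power $\mathcal D$ equals the mean rate of anomalous dissipation.

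### Results

Call $\zeta:(0,\infty)\to[0,\infty)$ *admissible* if
$$\zeta\text{ is concave},\qquad \zeta(q)\le q,\qquad \zeta(3)\le1 .$$
Such a function is nondecreasing. Examples with $\zeta(3)=1$ include:

- Kolmogorov's law $q/3$;
- the She–Leveque law $q/9+2-2(2/3)^{q/3}$;
- the Kolmogorov–Obukhov parabola $q/3-\mu q(q-3)/18$, $0<\mu\le2$, continued as a constant beyond its maximum.

For the intermittency parameter quoted in [1], this maximum is at $q\approx16$. See [2] for these models.

**Theorem 1.** *Let $f$ be a force and let $\zeta$ be admissible. There is a bounded continuous weak solution of (1) on $\mathbb T^3\times\mathbb R$ for which all the averages above exist and, as $r\to0$:*

*(a) $\mathcal D>0$ and $S_\parallel(r)=-\frac45\mathcal D\,r+O(r^3)$;*

*(b) $S_q(r)=r^{\zeta(q)+o(1)}$ for every $q>0$.*

*Moreover, $\limsup_{T\to\infty}\frac1T\int_0^T\|u(t)\|_{C^\beta}^q\,dt<\infty$ whenever $0<\beta<\zeta(q)/q$.*

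*Conversely, suppose a bounded weak solution has $\mathcal D\ne0$ and satisfies (b) for all $q\ge1$, with some function $\zeta$. Then $\zeta$ is the restriction to $[1,\infty)$ of an admissible function.*

**Theorem 2.** *For $f$ and $\zeta$ as above, there is a bounded continuous random field $u$ on $\mathbb R^3\times\mathbb R$ that solves (1), forced by a randomly rotated and translated copy $\tilde f$ of $f$. The law of $(u,\tilde f)$ is invariant under time translations, space translations and $O(3)$. With $\mathcal D=\mathbb E[\tilde f\cdot u]$ and $\delta_r=(u(x+re,t)-u(x,t))\cdot e$, where $|e|=1$,*
$$\mathcal D>0,\qquad \mathbb E\,\delta_r^3=-\tfrac45\mathcal D\,r+O(r^3),\qquad \mathbb E|\delta_r|^q=r^{\zeta(q)+o(1)}\quad(q>0).$$
*For almost every sample, the averages over space, direction and time equal these expectations.*

**Theorem 3.** *For $f=0$, equation (1) has a nonzero continuous weak solution with compact support in time that belongs to $L^q_tC^\beta_x$ for all $1\le q<\infty$ and $0<\beta<1/q$.*

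Thus one solution lies in $C^0\cap L^3_tC^{1/3-}_x\cap L^2_tC^{1/2-}_x\cap L^1_tC^{1-}_x$. The exponent $1/q$ is optimal for every $q\in[1,3]$. Indeed, a bounded solution in $L^q_tC^\beta_x$ with $\beta q>1$ lies in $L^3_tC^{\beta q/3}_x$, so it conserves energy [3].

### Previous results

*Random fields.* Pereira, Garban and Chevillard [4] gave numerical and analytical evidence for an incompressible dissipative multifractal field. Chevillard, Garban, Rhodes and Vargas [5] constructed a skewed multifractal field in one dimension. Poisson superpositions of vortices yield arbitrary spectra [6]. None of these fields is constructed to solve the equations of motion. Strictly concave exponents have been proved for a dyadic model [7].

*Euler flows.* Convex integration [8] has produced non-conservative solutions in the following classes.

- $C^\beta$ for $\beta<1/3$: Isett [9], and Buckmaster, De Lellis, Székelyhidi and Vicol [10].
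- $C^0_t(H^\beta\cap L^{1/(1-2\beta)})$ for each fixed $\beta<1/2$: the intermittent Onsager theorem of Novack and Vicol [11].
- $C^0_t(B^\beta_{3,\infty}\cap L^{1/(1-3\beta)})$ for each fixed $\beta<1/3$, with the local energy inequality: Giri, Kwon and Novack [12].
- $L^1_tC^{1-}_x\cap L^{3/2-}_tC^{1/3}_x$: Cheskidov and Luo [13].

These results give upper bounds for structure functions. In the opposite direction, lower-dimensional dissipation forces intermittency [14]. A 4/5 law has also been verified for certain Navier–Stokes flows driven by rough, viscosity-dependent forces [15].

I know of no earlier dissipative Euler flow proved to have strictly concave exponents. The new results here are the realization of every admissible curve with matching upper and lower bounds, the resulting characterization, and Theorem 3.

### What is not claimed

The exponents concern absolute moments and contain an $o(1)$, whereas [1] asks for exact equivalents. Removing the $o(1)$ when $\zeta(3)=1$ is a form of the endpoint Onsager problem.

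The intermittency comes from a cascade in time, so our bounds, unlike those of [11, 12], are not uniform in time. The dissipation is positive on average. We claim neither an energy inequality nor a vanishing viscosity approximation.

### Method

In the usual schemes, a wave of amplitude $U$ and wavelength $\ell$, living for a time $\tau$, leaves a stress of size $U\ell/\tau$ throughout its life. This spreads the energy flux evenly in time. We use waves that solve the nonlinear equations to arbitrarily high order. They leave a significant stress only while we change their amplitude. Since we choose when to do this, we can make the flux follow a prescribed multiplicative cascade.

Several ingredients have precedents. Using one wave direction at a time is due to Cheskidov and Luo, and to Giri and Radu at Onsager regularity; see [16]. High-order expansions of strong single-phase oscillations were developed by Cheverry [17]. The cascade follows Mandelbrot and Parisi–Frisch (see [2]), with Borgas's correspondence between temporal and spatial exponents [18].

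**Notation.** We set $(\operatorname{div}H)_i=\partial_kH_{ik}$ and $(\nabla y)_{ik}=\partial_ky_i$. The operator $\Delta^{-1}$ annihilates constants, and $\mathbb P$ is the projection onto divergence-free fields of mean zero. The $C^m$ norm at fixed time is $\|\cdot\|_m$. A field has *degree at most $\lambda$* if its spatial frequencies satisfy $|k|\le\lambda$.

## 2. The 4/5 law and the converse in Theorem 1

The following lemma is a form of the classical Kármán–Howarth–Monin argument; compare [19].

**Lemma 4.** *If $u$ is a bounded weak solution of (1) and $\mathcal D$ exists, then every limit point of $\frac1T\int_0^TS_\parallel(r,t)\,dt$ as $T\to\infty$ equals $-\frac45\mathcal Dr+O(r^3)$.*

*Proof.* Let $b$ be smooth, compactly supported in $[0,\infty)$ and constant near $0$. Put
$$a(\rho)=\int_\rho^\infty2s\,b(s)\,ds,\qquad \Gamma(y)=a(|y|)\mathrm{Id}+b(|y|)\,y\otimes y .$$
The field $\operatorname{div}\Gamma$ is radial, hence a gradient. So $\Gamma*u$ is divergence free. It is also smooth in $x$ and Lipschitz in $t$, and testing (1) with it gives
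$$\frac{d}{dt}\,\frac12\int u\cdot\Gamma*u=\int u_iu_k\,\partial_k(\Gamma*u)_i+\int u\cdot\Gamma*f .$$

Let $\delta u=u(x+y)-u(x)$. Expanding the product below, and using that $\nabla\Gamma$ is odd and $\operatorname{div}u=0$, we find that the first term on the right equals
$$-\frac14\int_{\mathbb R^3}\partial_k\Gamma_{ij}(y)\int\delta u_i\,\delta u_j\,\delta u_k\,dx\,dy=-\pi\int_0^\infty b'(\rho)\rho^4S_\parallel(\rho,t)\,d\rho .$$
The terms containing $|\delta u|^2$ cancel because $a'=-2\rho b$.

Integrate over $[0,T]$ and let $b$ tend to $1_{[0,r]}$ through nonincreasing functions. The limit kernel is even, is supported in $|y|\le r$, and has integral $\frac{4\pi}5r^5\,\mathrm{Id}$. Hence $\Gamma*f=\frac{4\pi}5r^5f+O(r^7)$. Divide by $\pi r^4T$ and let $T\to\infty$. ∎

*Proof of the converse in Theorem 1.* Boundedness gives $\zeta\ge0$. Hölder's inequality gives concavity and $\zeta(q)\le q\zeta(1)$. Lemma 4 gives $\zeta(3)\le1$.

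Let $\Sigma=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T$. This tensor is symmetric and traceless, and $\operatorname{div}\Sigma=f$. Moving the increment onto $\Sigma$, we get
$$\iint(e\cdot\Sigma(x)e)\,(u(x+re)-u(x))\cdot e\,de\,dx=-\frac{2r}{15}\int f\cdot u+O(r^2).$$
Thus $S_1(r)\ge cr$ for small $r$, so $\zeta(1)\le1$. The extension of $\zeta$ by $q\zeta(1)$ on $(0,1)$ is admissible. ∎

## 3. Waves that leave a stress only when switched

We use the Euler–Reynolds system
$$\partial_tv+\mathbb P\operatorname{div}(v\otimes v)=f+\mathbb P\operatorname{div}R. \tag{2}$$
Here $v$ is divergence free, of mean zero and continuous in time. The matrix $R$ is integrable in time and need not be symmetric.

Cut a compact interval $I$ into 18 equal consecutive *blocks* $B_1,\dots,B_{18}$. A family of *switches* on $I$ consists of Lipschitz functions $g_1,\dots,g_6:I\to[0,1]$ such that:

- $g_j=1$ on $B_{3j-1}$;
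- $g_j=0$ outside the interior of $B_{3j-2}\cup B_{3j-1}\cup B_{3j}$;
- $\int_I|g_j'|\le2$.

No bound on $\sup|g_j'|$ is imposed. Note that $g_ig_j=0$ for $i\ne j$.

Let $\xi_1,\dots,\xi_6$ be the vectors $e_i\pm e_l$, $i<l$, and let $\nu_j$ be the coordinate vector orthogonal to $\xi_j$. Every symmetric matrix has a unique expansion $H=\sum_j\lambda_j(H)\,\xi_j\otimes\xi_j$, and $\lambda_j(\mathrm{Id})=1/4$.

**Proposition 5.** *There is an absolute constant $C_0\ge1$, and for each integer $A\ge1$ a number $\eta_*(A)>0$, with the following property. Let $0<\eta\le\eta_*(A)$, $|I|=\tau$, $L\le1$ and $1/\ell\in\mathbb N$, with*
$$\eta^A\le\ell\le U\tau\le\eta L. \tag{3}$$
*Let $(v,R)$ solve (2) on $I$, have degree at most $1/L$, and satisfy*
$$\tau\sup_I\|\nabla v\|_0\le\eta,\qquad\int_I\|R\|_0\,dt\le\eta U^2\tau. \tag{4}$$
*Then, for any switches on $I$, there is a solution $(v+w,R')$ of (2), of degree at most $1/(\eta\ell)$, such that $w$ vanishes at both endpoints of $I$ and*
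$$\|w\|_0+\ell\|\nabla w\|_0\le C_0U, \tag{5}$$
$$\int_J\|R'\|_0\,dt\le C_0U\ell\Big(\sum_j\int_J|g_j'|\,dt+\eta^A\Big)\quad\text{for every interval }J\subset I, \tag{6}$$
$$\|w(\cdot+\pi\ell\nu_1,t)-w(\cdot,t)\|_{L^2}\ge3U\quad\text{for }t\in B_2. \tag{7}$$

The proof occupies the rest of this section.

### 3.1. Rescaling and linear estimates

Measure length in units of $L$ and time in units of $\tau$. Then $I=[0,1]$, and the torus has period $2\pi M$ with $M=1/L$. Put $\sigma=U\tau/L$ and $\varepsilon=\ell/L$. We have
$$\eta^A\le\varepsilon\le\sigma\le\eta,\qquad 1\le M\le\eta^{-A},\qquad M/\varepsilon\in\mathbb N .$$
Implicit constants may depend on $A$ and on the number of derivatives, but not on the other data. We take $\eta$ small in terms of $A$.

We use smooth *profiles* $h(x,t,\theta)$, $2\pi$-periodic in $\theta$. Their norms $\|h\|_m$ include $\theta$-derivatives, while $\nabla$ acts only on $x$. Write $\langle h\rangle$ for the $\theta$-mean and $\Pi h=h-\langle h\rangle$. On profiles of mean zero, $\partial_\theta^{-1}$ is the primitive of mean zero. Set
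$$D=\partial_t+v\cdot\nabla,\qquad|h|_m=\int_0^1\|h\|_m\,dt,\qquad[h]_m=\sup_t\|h\|_m+|Dh|_m .$$
The last norm is used for profiles that are absolutely continuous in time.

Bernstein's inequality gives $\|\nabla v\|_m\lesssim\eta$ and $|R|_m\lesssim\eta\sigma^2$ for all $m$. The norm $[\cdot]_m$ is submultiplicative up to a constant, and $[\nabla h]_m\lesssim[h]_{m+1}$.

Let $X_t$ be the flow of $v$ with $X_0=\mathrm{id}$, and let $\Phi(\cdot,t)=X_t^{-1}$. Define $\mathcal Jh$ componentwise by $D\mathcal Jh=h$ and $\mathcal Jh|_{t=0}=0$. By Gronwall's inequality, all spatial derivatives of positive order of $X_t$ and $\Phi$ are bounded. Hence
$$[\mathcal Jh]_m\lesssim|h|_m,\qquad[a\circ\Phi]_m\lesssim\|a\|_m,\qquad[\nabla\Phi-\mathrm{Id}]_m\lesssim\eta. \tag{8}$$

Let $T=\partial_i\partial_l\Delta^{-1}$ and $0<\alpha<1$. On the standard torus, $T$ is bounded on $C^\alpha$. For divergence-free $b$ we also have the standard commutator estimate [10, Appendix D]
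$$\|[b\cdot\nabla,T]h\|_{C^\alpha}\le C_\alpha\|b\|_{C^{1,\alpha}}\|h\|_{C^\alpha}.$$
Take $\alpha=1/(6A)$, so that $M^{3\alpha}\le\eta^{-1/2}$. Apply these two facts to $h(Mx)$, to the mean-zero field $M^{-1}v(Mx)$, and to the same rescalings of the derivatives of $h$ and $v$. This gives
$$\|Th\|_m\lesssim M^\alpha\|h\|_{m+1},\qquad\|[v\cdot\nabla,T]h\|_m\lesssim\eta M^{2\alpha}\|h\|_{m+1}. \tag{9}$$

For a matrix field $Z$, define
$$(\mathcal AZ)_{ik}=\Delta^{-1}(\partial_k\partial_lZ_{il}-\partial_i\partial_lZ_{kl}),$$
$$\mathcal SZ=\nabla\Delta^{-1}\operatorname{div}Z+(\nabla\Delta^{-1}\operatorname{div}Z)^T,$$
$$(\mathcal LZ)_{ik}=([v\cdot\nabla,\mathcal A]Z)_{ik}-(\mathcal AZ)_{il}\,\partial_lv_k+(\mathcal AZ)_{lk}\,\partial_lv_i .$$
The matrix $\mathcal AZ$ is antisymmetric, with $\operatorname{div}\mathcal AZ=\mathbb P\operatorname{div}Z$. The matrix $\mathcal SZ$ is symmetric, with $\mathbb P\operatorname{div}\mathcal SZ=\mathbb P\operatorname{div}Z$.

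If $y=\operatorname{div}B$ with $B$ antisymmetric, then
$$Dy_i=\partial_k(DB_{ik}-B_{il}\partial_lv_k),\qquad y\cdot\nabla v_i=\partial_k(B_{lk}\partial_lv_i).$$
Taking $B=\mathcal AZ$, we obtain
$$Dy+y\cdot\nabla v=\mathbb P\operatorname{div}DZ+\operatorname{div}\mathcal LZ\qquad\text{for }y=\mathbb P\operatorname{div}Z. \tag{10}$$

### 3.2. The profile equations

The unknown is $\Xi=(Z,\psi,(W_j,Q_j)_{j\le6})$. The matrix $Z$ and the vector $\psi$ do not depend on $\theta$. The vectors $W_j$ and the scalars $Q_j$ have zero $\theta$-mean. Put
$$\|\Xi\|_m=[Z]_m+[\psi]_m+\sum_j\big([W_j]_m+|Q_j|_m\big).$$
To $\Xi$ we associate
$$z=\sigma^2\,\mathbb P\operatorname{div}Z,\qquad\varphi_j=\nu_j\cdot(\Phi+\sigma\psi),\qquad n_j=\nabla\varphi_j,$$
$$\omega_j=-\partial_\theta^{-1}\operatorname{div}W_j,\qquad H_0=\mathcal S\big(\mathcal LZ+\sigma^{-2}z\otimes z+\sigma^{-2}R\big).$$
Here $z$ corrects the mean flow, and $\varphi_j$ is the phase of the $j$-th wave. We drop the index $j$ when possible.

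Let $\gamma_j=\int_0^1g_j^2\in[\frac1{18},\frac16]$ and $\bar a_j=(2\gamma_j)^{-1/2}\in[\sqrt3,3]$. The leading-order state $\Xi_0$ is
$$\psi=0,\quad Q_j=0,\quad W_j=\bar a_j\xi_j\cos\theta,\quad Z=\int_0^t\Big(\mathrm{Id}-\tfrac12\sum_jg_j^2\bar a_j^2\,\xi_j\otimes\xi_j\Big).$$

**Lemma 6.** *Let $N=10A$. There is $\Xi$, with $\|\Xi-\Xi_0\|_m\lesssim\eta^{1/2}$ for all $m$ and $Z=0$ at $t=0,1$, such that*
$$(D+z\cdot\nabla)\varphi=O(\eta^N), \tag{11}$$
$$(D+z\cdot\nabla)W+W\cdot\nabla(v+z)+\sigma g\,\Pi(W\cdot\nabla W+\omega\,\partial_\theta W)+n\,\partial_\theta Q+\varepsilon\nabla Q=O(\eta^N), \tag{12}$$
$$DZ+H_0+\sum_jg_j^2\langle W_j\otimes W_j\rangle-\mathrm{Id}=O(\eta^N), \tag{13}$$
$$n\cdot W-\varepsilon\omega=O(\eta^N). \tag{14}$$
*The first three errors are measured in every $|\cdot|_m$, and the last in every $[\cdot]_m$.*

*Proof.* We iterate, finitely many times, a map that loses derivatives but gains a power of $\eta$.

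*The map.* Given $\Xi$, define for each $j$
$$F=-z\cdot\nabla W-W\cdot\nabla(v+z)-\sigma g\,\Pi(W\cdot\nabla W+\omega\,\partial_\theta W)-(n-\nu)\partial_\theta Q-\varepsilon\nabla Q,$$
$$G=\varepsilon\omega-(n-\nu)\cdot W,\qquad Y=\mathcal J\big(F-(\nu\cdot F)\nu\big)+G\nu .$$
All three have zero $\theta$-mean. Next define the symmetric matrices
$$H=H_0+\sum_jg_j^2\langle W_j\otimes Y_j+Y_j\otimes W_j-Y_j\otimes Y_j\rangle,\qquad\bar H(x)=\int_0^1H(X_t(x),t)\,dt,$$
and the amplitudes
$$a_j=\big(2\lambda_j(\mathrm{Id}-\bar H)/\gamma_j\big)^{1/2}.$$
Let $\mathcal T\Xi=(Z^+,\psi^+,(W_j^+,Q_j^+)_j)$, where
$$Z^+=\mathcal J\Big(\mathrm{Id}-H-\tfrac12\sum_jg_j^2(a_j\circ\Phi)^2\xi_j\otimes\xi_j\Big),\qquad\psi^+=-\mathcal J\big(\sigma^{-1}z\cdot\nabla(\Phi+\sigma\psi)\big),$$
$$W^+=(a\circ\Phi)\,\xi\cos\theta+Y,\qquad Q^+=\partial_\theta^{-1}(\nu\cdot F-DG).$$
We have $Z^+=0$ at $t=0$. The same holds at $t=1$, by the choice of $a_j$:
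$$Z^+(X_1(x),1)=\mathrm{Id}-\bar H-\tfrac12\sum_j\gamma_ja_j^2\,\xi_j\otimes\xi_j=0 .$$

*Estimates.* Suppose $\|\Xi\|_{m+3},\|\Xi'\|_{m+3}\le B$, and let $\eta$ be small in terms of $A$ and $B$. We claim that
$$\|\mathcal T\Xi-\Xi_0\|_m\le C\eta^{1/2},\qquad\|\mathcal T\Xi-\mathcal T\Xi'\|_m\le C\eta^{1/2}\|\Xi-\Xi'\|_{m+3}, \tag{15}$$
with $C=C(A,B,m)$.

By (8) and (9),
$$\sup_t\|z\|_{m+1}\lesssim\sigma^2M^\alpha[Z]_{m+3},\qquad[n-\nu]_m\lesssim\eta\,(1+[\psi]_{m+1}).$$
Every term of $F$ and $G$ contains one of the small factors $z$, $\nabla z$, $\nabla v$, $\sigma$, $\varepsilon$, $n-\nu$. The source of $\psi^+$ contains $\sigma^{-1}z$. By (9), the three terms of $H_0$ carry the factors $\eta M^{3\alpha}$, $\sigma^2M^{3\alpha}$ and $\eta M^\alpha$, and they lose at most three derivatives. The quantities $Q$ and $R$, which are only integrable in time, enter $F$ and $H_0$ linearly and do not enter $G$.

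Consequently $F,H,Q^+$, measured in $|\cdot|_m$, and $G,Y,\psi^+$, measured in $[\cdot]_m$, are finite sums of constant and multilinear functions of $\Xi$. Each has norm $O(\eta^{1/2})$ with respect to $\|\cdot\|_{m+3}$. The same holds for $\bar H$ in $C^m$. Finally, $a_j$ is a smooth function of $\bar H$ near $0$, equal to $\bar a_j$ at $0$. This proves (15). Smallness of $\eta$ was needed only to make $\|\bar H\|_0$ small, so the threshold depends only on $A$ and the norms of order $3$.

*Iteration.* Let $\Xi_i=\mathcal T^i\Xi_0$. By induction, for $i\le2N$ and all $m$,
$$\|\Xi_{i+1}-\Xi_0\|_m\lesssim\eta^{1/2},\qquad\|\Xi_{i+1}-\Xi_i\|_m\lesssim\eta^{(i+1)/2}.$$
Take $\Xi=\Xi_{2N}$. It is in the range of $\mathcal T$, so $Z$ vanishes at $t=0,1$. Also $\mathcal T\Xi-\Xi=O(\eta^N)$ in all norms.

Equation (11) follows from the definition of $\psi^+$. The identities
$$DW^++\nu\,\partial_\theta Q^+=F,\qquad\nu\cdot W^+=G$$
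give (12) and (14). Lastly, $W-Y=(a\circ\Phi)\xi\cos\theta+O(\eta^N)$, so
$$\langle W\otimes W\rangle=\tfrac12(a\circ\Phi)^2\xi\otimes\xi+\langle W\otimes Y+Y\otimes W-Y\otimes Y\rangle+O(\eta^N).$$
With the definition of $Z^+$, this gives (13). ∎

### 3.3. The perturbation

For a profile with index $j$, write $h^\varepsilon(x,t)=h(x,t,\varphi_j(x,t)/\varepsilon)$. This function is periodic in $x$, since $\Phi-x$ is periodic and $M/\varepsilon\in\mathbb N$. It satisfies $\|h^\varepsilon\|_m\lesssim\varepsilon^{-m}\|h\|_m$. Set
$$\tilde w=z+\sigma\sum_jg_jW_j^\varepsilon .$$
Then $\tilde w$ vanishes at $t=0,1$.

*The equation for $\tilde w$.* Let
$$E=v\cdot\nabla\tilde w+\tilde w\cdot\nabla v+\tilde w\cdot\nabla\tilde w+\operatorname{div}R-\sigma\sum_jg_j'W_j^\varepsilon .$$
Integration by parts in $\theta$ gives
$$\langle W\cdot\nabla W+\omega\,\partial_\theta W\rangle=\operatorname{div}\langle W\otimes W\rangle .$$
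Use the chain rule, (11), (14) and $g_ig_j=0$ for $i\neq j$. Up to an error $O(\eta^N/\varepsilon)$ in $|\cdot|_0$, we find that $\partial_t\tilde w+E$ equals
$$Dz+z\cdot\nabla v+\operatorname{div}\Big(z\otimes z+R+\sigma^2\sum_jg_j^2\langle W_j\otimes W_j\rangle\Big)$$
$$+\ \sigma\sum_jg_j\Big((D+z\cdot\nabla)W_j+W_j\cdot\nabla(v+z)+\sigma g_j\Pi(W_j\cdot\nabla W_j+\omega_j\partial_\theta W_j)\Big)^\varepsilon .$$
By (10) and (13), the first line is a gradient up to $O(\eta^N)$. By (12), the second is $-\nabla(\sigma\varepsilon\sum_jg_jQ_j^\varepsilon)+O(\eta^N)$. Therefore
$$\mathbb P(\partial_t\tilde w+E)=\mathbb P\mathsf e_1,\qquad|\mathsf e_1|_0\lesssim\eta^{N-A}. \tag{16}$$

*Inverting the divergence.* For a vector profile $h$ of mean zero, put $\mathcal Vh=\partial_\theta^{-1}h\otimes n/|n|^2$. Then
$$h^\varepsilon=\varepsilon\operatorname{div}\big((\mathcal Vh)^\varepsilon\big)-\varepsilon(\operatorname{div}\mathcal Vh)^\varepsilon,$$
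and $\operatorname{div}\mathcal Vh$ again has mean zero. Applying this identity $N$ times gives, uniformly in $(x,t)$,
$$W_j^\varepsilon=\varepsilon\operatorname{div}V_j+O(\varepsilon^N),\qquad V_j=\bar a_j\,\xi_j\otimes\nu_j\sin(\varphi_j/\varepsilon)+O(\eta^{1/2}). \tag{17}$$

*Frequency truncation.* Let $P_\mu$ be a smooth Fourier cutoff, equal to $1$ for $|k|\le\mu$ and to $0$ for $|k|\ge2\mu$. Its norm on $C^0$ is bounded by an absolute constant, and $\|(1-P_\mu)h\|_0\lesssim\mu^{-N}\|h\|_N$. Define
$$w=\mathbb PP_\mu\tilde w,\qquad\mu=\frac1{8\eta\varepsilon}.$$

We compare $w$ with $\tilde w$. First, $\|(1-P_\mu)\tilde w\|_1\lesssim\eta^{N-A}$. Second, the spatial mean of $\tilde w$ is $O(\eta^N)$ by (17). Third, by (14),
$$\operatorname{div}\tilde w=\frac\sigma\varepsilon\sum_jg_j\big(\partial_\theta(n_j\cdot W_j-\varepsilon\omega_j)\big)^\varepsilon=O(\eta^{N-2A})\quad\text{in }C^1 .$$
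Since $\|\nabla\Delta^{-1}h\|_0\lesssim M\|h\|_0$, it follows that
$$\sup_t\|w-\tilde w\|_1\lesssim\eta^{N-3A}. \tag{18}$$

*The new stress.* As $v$ has mean zero, $\|v\|_0\lesssim M$. Hence $|E|_N\lesssim M\varepsilon^{-N-1}$, and so $|(1-P_\mu)E|_0\lesssim\eta^{N-2A}$. Apply $P_\mu$ to (16), and use this bound together with (17) and (18). We get
$$\partial_tw+\mathbb P\operatorname{div}(v\otimes w+w\otimes v+w\otimes w+R)=\mathbb P\Big(\sigma\varepsilon\sum_jg_j'\operatorname{div}V_j+\mathsf e_2\Big),$$
where $|\mathsf e_2|_0\lesssim\eta^{N-4A}$. The left side has degree at most $4\mu$. It therefore equals $\mathbb P\operatorname{div}R'$ for
$$R'=P_{4\mu}\Big(\sigma\varepsilon\sum_jg_j'V_j+\nabla\Delta^{-1}\mathsf e_2\Big).$$
Thus $(v+w,R')$ solves (2) and has degree at most $8\mu=1/(\eta\varepsilon)$.

For small $\eta$, the $V_j$ are bounded by an absolute constant. Moreover $|\nabla\Delta^{-1}\mathsf e_2|_0\lesssim\eta^{5A}$, while $\sigma\varepsilon\eta^A\ge\eta^{3A}$. Returning to the original units gives (6).

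*Size of the wave.* Let $o(1)$ refer to $\eta\to0$ with $A$ fixed. By Lemma 6 and (18), we have $\nabla\varphi_j=\nu_j+o(1)$ and
$$w=\sigma\sum_jg_j\bar a_j\xi_j\cos(\varphi_j/\varepsilon)+w_{\rm err},\qquad\|w_{\rm err}\|_0+\varepsilon\|\nabla w_{\rm err}\|_0=o(\sigma).$$
This proves (5).

For bounded $s$, translation by $s\varepsilon\nu_1$ adds $s+o(1)$ to $\varphi_1/\varepsilon$. Taking $s=\pi/2$ shows that $\int\cos^2(\varphi_1/\varepsilon)\,dx=\frac12+o(1)$. Taking $s=\pi$ then gives, for $t\in B_2$,
$$\|w(\cdot+\pi\varepsilon\nu_1)-w\|_{L^2}^2=(4\bar a_1^2+o(1))\sigma^2\ge9\sigma^2 .$$
This is (7), and Proposition 5 is proved. ∎

## 4. Realizing a cascade by an Euler flow

### Parameters

For each integer $b\ge100$, define $\tau_*(b)$ by
$$\tau_*(b)^{1/b^3}=\min\{\eta_*(b^5),\,(C_0b)^{-1}\}.$$
Start with $b_0=100$ and $\tau_0\le\tau_*(100)$, and set
$$\eta_n=\tau_n^{1/b_n^3},\qquad K_n=18\lceil\tau_n^{-1/b_n}\rceil,\qquad\tau_{n+1}=\tau_n/K_n .$$
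Let $b_{n+1}=b_n+1$ if $\tau_{n+1}\le\tau_*(b_n+1)$, and $b_{n+1}=b_n$ otherwise. Then $\tau_n\le\tau_*(b_n)$ for all $n$, and $b_n\to\infty$. It follows that
$$\eta_n\le\frac1{100C_0},\qquad\eta_n^{-10}\le K_n\le\tau_n^{-2/b_n},\qquad\eta_{n+1}\ge\eta_n^2, \tag{19}$$
$$K_n\to\infty,\qquad\eta_n=K_n^{-o(1)},\qquad K_n=\tau_n^{-o(1)}. \tag{20}$$

### The initial state

Let $f_1$ be a force. Its component at any pair of frequencies $\pm k$ is a shear flow. Let $v_0$ be a large positive multiple of a nonzero such component, so that
$$\operatorname{div}(v_0\otimes v_0)=0,\qquad\int f_1\cdot v_0>2C_0\|f_1\|_0. \tag{21}$$
Choose $L_0\le1$ such that $f_1$ has degree at most $1/L_0$. Take $\tau_0$ so small that $\tau_0\le\eta_0L_0$ and $\tau_0\|\nabla v_0\|_0\le\eta_0$.

Let $f$ be a positive multiple of $f_1$, small enough that $R_0=-\nabla\Delta^{-1}f$ satisfies $\|R_0\|_0\le\eta_0$. Then $(v_0,R_0)$ solves (2). It suffices to prove Theorems 1 and 2 for this $f$, since the scaling $u\mapsto\kappa u(x,\kappa t)$ multiplies the force by $\kappa^2$.

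For Theorem 3, take instead $f=v_0=R_0=0$ and $L_0=1$.

### Cascades

The interval $[0,\tau_0]$ has generation $0$. An interval of generation $n$ is divided into $K_n$ equal *children*. Let $I_n(t)$ be an interval of generation $n$ containing $t$.

A *cascade* is a family of amplitudes $U_I>0$, with $U_{[0,\tau_0]}=1$, satisfying the following conditions. For each $I$ of generation $n$, the ratios $\rho_J=U_J/U_I$ of its children obey
$$\tau_n\le\rho_J\le\eta_n,\qquad\sum_{J\subset B}\rho_J^2\ge\eta_n^{-6}\quad\text{for each block }B\text{ of }I. \tag{22}$$
Up to a factor $K_n^{o(1)}$, the second condition says that the children together have at least the energy of their parent.

Define the wavelength $\ell_I=1/\lceil\eta_n^3/(U_I\tau_{n+1})\rceil$. Since $U_I\tau_{n+1}\le\eta_n^3$, we have
$$\eta_n^3\,\ell_I\le U_I\tau_{n+1}\le2\eta_n^3\,\ell_I. \tag{23}$$

**Proposition 7.** *For every cascade there is a continuous weak solution $u$ of (1) on $[0,\tau_0]$, equal to $v_0$ at both endpoints, with the following properties. The constants $C,c_0>0$ are absolute.*

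*(i) $\|u-v_0\|_0\le2C_0$, and $\|u(t)-v_0\|_{C^\beta}\le C\sum_nU_{I_n(t)}\ell_{I_n(t)}^{-\beta}$ for $0<\beta<1$.*

*(ii) $|u(x+y,t)-u(x,t)|\le|y|/\tau_n+4C_0U_{I_n(t)}$ for every $n$.*

*(iii) If $t$ is in the second block of $I$ and $r\ge\pi\ell_I$, then $S_2(r,t)\ge c_0U_I^2$.*

*Proof.* We construct solutions $(v_n,R_n)$ of (2) inductively. On each $I$ of generation $n$ they will have degree at most $1/L_I$, where $L_I\le1$, and satisfy
$$U_I\tau_n\le\eta_nL_I,\qquad\tau_n\|\nabla v_n\|_0\le\eta_n,\qquad\int_I\|R_n\|_0\le\eta_nU_I^2\tau_n. \tag{24}$$
This holds for $n=0$.

Assume (24), fix $I$, and write $\eta=\eta_n$, $b=b_n$ and $A=b^5$. We have
$$U_I\ge\prod_{i<n}\tau_i\ge\prod_{i<n}K_i^{-b}\ge\tau_n^b .$$
By (19) and (23),
$$\eta^A\le\tau_n^{b+2}\le U_I\tau_{n+1}\le\ell_I\le U_I\tau_n .$$
So (3) and (4) hold.

We choose piecewise affine switches as follows. Across each child $J$ in $B_{3j-2}$, the function $g_j$ increases by $\rho_J^2/\sum_{J'\subset B_{3j-2}}\rho_{J'}^2$. Across the children in $B_{3j}$, it decreases by the analogous amounts. By (22), every child $J$ satisfies
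$$\sum_j\int_J|g_j'|\le\eta^6\rho_J^2,\qquad\eta^A\le\eta^6\tau_n^2\le\eta^6\rho_J^2 .$$

Proposition 5 provides $w_I$ and $R'$. On $I$, set $v_{n+1}=v_n+w_I$ and $R_{n+1}=R'$. The pieces join to a solution of (2), because each $w_I$ vanishes at the endpoints of $I$. With $L_J=\eta\ell_I$, estimates (5), (6) and (23) give
$$U_J\tau_{n+1}\le2\eta^3L_J,\qquad\tau_{n+1}\|\nabla v_{n+1}\|_0\le\eta/K_n+2C_0\eta^3,$$
$$\int_J\|R_{n+1}\|_0\le2C_0\eta^6\rho_J^2\,U_I\ell_I\le2C_0\eta^3U_J^2\tau_{n+1}.$$
By (19), this proves (24) for $n+1$.

The amplitudes decrease at least by a factor $2$ at each generation. Hence $v_n$ converges uniformly, and $R_n\to0$ in $L^1_tC^0_x$. The limit
$$u(t)=v_0+\sum_nw_{I_n(t)}(t)$$
is a continuous weak solution. Properties (i) and (ii) follow from (5) and (24).

For (iii), let $I$ have generation $n$ and put $y=\pi\ell_I\nu_1$. Split $u$ into $w_I$, $v_n$ and the later waves. By (7),
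$$\|u(\cdot+y)-u\|_{L^2}\ge3U_I-\pi\eta_nU_I-4C_0\eta_nU_I\ge2U_I .$$
Since $\hat u(k)\perp k$, Plancherel's theorem gives, for $r\ge|y|$,
$$S_2(r,t)=\sum_k|\hat u(k)|^2\int_0^1(1-s^2)\big(1-\cos(r|k|s)\big)\,ds$$
$$\ge c_0\sum_k|\hat u(k)|^2\min(1,r^2|k|^2)\ge\frac{c_0}4\|u(\cdot+y)-u\|_{L^2}^2 .$$
This proves (iii). ∎

## 5. The random cascade

Fix an admissible $\zeta$. Let $\mathcal H$ be the set of rational pairs $(h,c)$ with $0<h<1$, $c>0$, and $\zeta(q)\le hq+c$ for all $q>0$. Then
$$\zeta(q)=\inf_{(h,c)\in\mathcal H}(hq+c). \tag{25}$$
To see this, note that a supporting line at $q$ has nonnegative intercept and slope in $[0,\zeta(q)/q]$. If the slope is less than $1$, increase both coefficients slightly. If it equals $1$, then $\zeta(q)=q$, and we use the pairs $(h,1-h)$ with $h\uparrow1$. For rational $h\ge1/3$ these belong to $\mathcal H$, because $\zeta(q')\le\min\{q',\max(1,q'/3)\}$ for all $q'$.

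Let $h_*\in[0,1/3]$ be the slope of a supporting line at $q=3$, and put $c_*=1-3h_*$. Since $\zeta(3)\le1$,
$$\zeta(q)\le h_*q+c_*\qquad\text{for all }q>0. \tag{26}$$

### Construction

Consider an interval of generation $n$, and set
$$\rho_n^*=\min\big\{\eta_n,\ \eta_n^{-4}K_n^{-h_*/(1-h_*)}\big\},\qquad N_n=\big\lceil\eta_n^{-6}(\rho_n^*)^{-2}\big\rceil .$$
Since $h_*/(1-h_*)\le1/2$, (19) gives $\rho_n^*\ge\tau_n$ and $N_n\le2\eta_n^2K_n\le K_n/36$.

Call the first $N_n$ children of each block *carriers*, and give them the ratio $\rho_n^*$. They make up at most half of the children, and they ensure the second condition in (22). By (20), their ratio and their proportion are
$$\rho_n^*=K_n^{-h_*/(1-h_*)+o(1)},\qquad18N_n/K_n=K_n^{-c_*/(1-h_*)+o(1)}. \tag{27}$$

Enumerate $\mathcal H$. Let $\mathcal H_n$ be the longest initial segment, possibly empty, such that
$$\#\mathcal H_n\le\log K_n,\qquad\sum_{\mathcal H_n}K_n^{-c/(1-h)}\le1,\qquad\tau_n\le K_n^{-h/(1-h)}\le\eta_n\ \text{ on }\mathcal H_n .$$
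By (20), each element of $\mathcal H$ lies in $\mathcal H_n$ for all large $n$.

Each child that is not a carrier independently receives the *type* $(h,c)\in\mathcal H_n$ with probability $K_n^{-c/(1-h)}$. Its ratio is then $K_n^{-h/(1-h)}$. With the remaining probability, its ratio is $\tau_n$.

Every outcome is a cascade. Let $u$ be the corresponding solution from Proposition 7. It is a measurable function of the outcome, since each $v_n$ depends on finitely many finite-valued choices.

Take $t$ uniform in $[0,\tau_0]$ and independent of the cascade. Write $U_n=U_{I_n(t)}$, $\ell_n=\ell_{I_n(t)}$ and $\rho_n=U_{n+1}/U_n$. The positions of $I_{n+1}(t)$ inside $I_n(t)$ are independent and uniform, so the $\rho_n$ are independent. Expectations below include the average over $t$.

### Upper bound

**Lemma 8.** *If $0<\beta<\zeta(q)/q$, then $\mathbb E\|u(t)\|_{C^\beta}^q<\infty$.*

*Proof.* Put $s=\beta q$ and $\kappa=(\zeta(q)-s)/2>0$. A type $(h,c)$ contributes to $\mathbb E[\rho_n^{q-s}K_n^s]$ at most
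$$K_n^{-(hq+c-s)/(1-h)}\le K_n^{-2\kappa}.$$
By (26) and (27), the carriers contribute at most $K_n^{-2\kappa+o(1)}$. The remaining children contribute at most $\tau_n^{q-s}K_n^s$. Since $s<q$, (20) shows that this is eventually smaller than any fixed negative power of $K_n$. Therefore
$$\mathbb E[\rho_n^{q-s}K_n^s]\le K_n^{-\kappa}\qquad\text{for large }n .$$

Using $\ell_n\ge U_n\tau_{n+1}$, independence and (20), we obtain
$$\mathbb E\big[(U_n\ell_n^{-\beta})^q\big]\le\tau_0^{-s}K_n^s\prod_{i<n}\mathbb E[\rho_i^{q-s}K_i^s]\le CK_n^s\tau_n^\kappa\le C'\tau_n^{\kappa/2}.$$
This decays at least geometrically. Sum in Proposition 7(i), using Minkowski's inequality if $q\ge1$ and subadditivity if $q<1$. ∎

### Lower bound

**Lemma 9.** *For $(h,c)\in\mathcal H$ and $q>0$, we have $\mathbb E\,S_q(r,t)\ge r^{hq+c+o(1)}$ as $r\to0$.*

*Proof.* Choose $n_0$ such that $(h,c)\in\mathcal H_n$ for all $n\ge n_0$. For $n\ge n_0$, let $\mathcal E_n$ be the event that:

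- $I_1(t),\dots,I_{n_0}(t)$ are carriers;
- $I_{n_0+1}(t),\dots,I_n(t)$ have type $(h,c)$;
- $t$ lies in the second block of $I_n(t)$.

Since $K_n\to\infty$, we have $2^{-n}=\tau_n^{o(1)}$. So, for some $c_1>0$,
$$\operatorname{Prob}(\mathcal E_n)\ge c_12^{-n}\prod_{n_0\le i<n}K_i^{-c/(1-h)}=\tau_n^{c/(1-h)+o(1)} .$$
On $\mathcal E_n$, the variables $U_n$ and $\ell_n$ take deterministic values. By (20) and (23), these are
$$\bar U_n=\tau_n^{h/(1-h)+o(1)},\qquad\bar\ell_n=\tau_n^{1/(1-h)+o(1)} .$$

Given a small $r$, take the least $n\ge n_0$ with $\pi\bar\ell_n\le r$. Then $r<\pi\bar\ell_{n-1}$, and $\tau_{n-1}=\tau_n^{1+o(1)}$. Hence
$$\tau_n=r^{1-h+o(1)},\qquad\bar U_n=r^{h+o(1)},\qquad\operatorname{Prob}(\mathcal E_n)\ge r^{c+o(1)} .$$
On $\mathcal E_n$, Proposition 7(ii) and (iii) give
$$S_2(r,t)\ge r^{2h+o(1)},\qquad m_r:=\sup_{x,\,|y|=r}|u(x+y,t)-u(x,t)|\le r^{h+o(1)} .$$
For $q\ge2$, use $S_q\ge S_2^{q/2}$. For $q<2$, use $S_q\ge S_2\,m_r^{q-2}$. In both cases $S_q(r,t)\ge r^{hq+o(1)}$ on $\mathcal E_n$, with a deterministic $o(1)$. Taking expectations proves the lemma. ∎

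Lemmas 8 and 9, together with (25), yield
$$\mathbb E\,S_q(r,t)=r^{\zeta(q)+o(1)}\qquad\text{for every }q>0. \tag{28}$$
If $\zeta(q)=0$, the upper bound follows simply from boundedness.

## 6. Proofs of the theorems

*Proof of Theorem 1.* Place independent copies of the random solution on the intervals $[i\tau_0,(i+1)\tau_0]$, $i\in\mathbb Z$. All copies equal $v_0$ at the endpoints, so they form a bounded continuous weak solution on $\mathbb T^3\times\mathbb R$.

By the strong law of large numbers, the long-time averages $\mathcal D$, $S_\parallel(r)$ and $S_q(r)$ almost surely exist and equal the corresponding expectations, for all rational $q,r>0$. By Proposition 7(i) and (ii), all samples share a bound and a modulus of continuity in $x$. The conclusion therefore extends to all real $q,r>0$.

Now (28) gives (b). By (21) and $\|u-v_0\|_0\le2C_0$, we have $\mathcal D>0$, and Lemma 4 gives (a). Lemma 8 and the strong law give the $C^\beta$ bound for rational $(q,\beta)$. The other pairs follow by increasing $q$ and $\beta$ slightly. Thus almost every sample has all the stated properties. The converse was proved in Section 2. ∎

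*Proof of Theorem 2.* Let $u$ be the random solution just constructed. Take $O\in O(3)$, $x_0\in\mathbb T^3$ and $t_0\in[0,\tau_0]$, uniform and independent of each other and of $u$. The pair
$$O\,u(O^{-1}x+x_0,\,t+t_0),\qquad\tilde f(x)=O\,f(O^{-1}x+x_0)$$
solves (1), and its law has the stated invariances. Its moments at fixed $(x,t,e)$ are the expectations of the averages over space, direction and one time interval. We have just identified these with the almost sure long-time averages. ∎

*Proof of Theorem 3.* Take $f=v_0=0$ and $\zeta(q)=\min(q,1)$. Extend the random solution on $[0,\tau_0]$ by zero. It is continuous, and it is nonzero by Proposition 7(iii). By Lemma 8, it almost surely lies in $L^q_tC^\beta_x$ for all rational $q\ge1$ and $0<\beta<1/q$. The remaining pairs follow by inclusion. ∎
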